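\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Ad{\mathbb A}
\newcommand\CQ{\mathcal Q}
\newcommand\CP{\mathcal P}
\newcommand\HC{\mathcal H}
\newcommand\fp{\mathfrak p}
\newcommand\fg{\mathfrak g}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
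\DeclareMathOperator{\obs}{obs}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Asymptotically optimal systoles]{Asymptotically optimal growth of
systole of complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Comparison with an embedded ball shows that a closed complex hyperbolic
$n$-manifold satisfies $\sys\le\frac1n\log\vol+O(1)$. Earlier constructions
reach only $\frac{2}{n(n+2)}\log\vol$. We show that this volume bound, the
Riemannian counterpart of the Moore bound, is asymptotically sharp as the
dimension grows: there are closed manifolds with
$\sys\ge\frac{n+1}{n(n+2)}\log\vol-O(1)$. The main tool is an estimate for the
reduced norm in an order of a division algebra, extending the trace estimate
of Katz, Schaps and Vishne. We also find the exact systole constant of the
principal congruence covers in every arithmetic commensurability class.
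Consequences include dense ball packings, and hyperbolic groups whose balls
embed in finite quotients of nearly the same size.
\end{abstract}

\maketitle
\tableofcontents

\section{Orders in division algebras and complex hyperbolic manifolds}

A space without short closed geodesics contains a large embedded ball, and so
it cannot be small. For regular graphs this observation is the Moore bound.
For locally symmetric spaces it bounds the systole by a multiple of the
logarithm of the volume. Congruence covers of arithmetic manifolds show that
the logarithm is the right order of growth; see \cite[3.C.6]{Gr} and
\cite{LLM}. We are concerned with the multiplicative constant.

\begin{defn}
Let $\HC$ be a symmetric space of noncompact type, and let
$h=\lim_{R\to\infty}R^{-1}\log\vol B(R)$ be its volume entropy. The
\emph{systole} $\sys(X)$ of a manifold $X$ covered by $\HC$ is the least
length of a closed geodesic. We set
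\[
\kappa(\HC)=\limsup_{\vol(X)\to\infty}\frac{h\,\sys(X)}{\log\vol(X)},
\]
where $X$ runs over the closed manifolds covered by $\HC$.
\end{defn}

The number $\kappa(\HC)$ does not change when the metric is rescaled. An open
ball of radius $\sys(X)/2$ embeds in $X$, which gives the \emph{volume bound}
\begin{equation}\label{moore}
\kappa(\HC)\le2 .
\end{equation}
The problem is to decide how far \eqref{moore} is from the truth.

P.~Buser and P.~Sarnak \cite{BS} proved $\kappa\ge\frac43$ for the hyperbolic
plane. The same constant occurs for the graphs of G.~Margulis \cite{Mar} and of
A.~Lubotzky, R.~Phillips and P.~Sarnak \cite{LPS}. M.~Katz, M.~Schaps and
U.~Vishne \cite{KSV} obtained it for the principal congruence covers of all
compact arithmetic surfaces and hyperbolic $3$-manifolds. It is exact along
such towers of surfaces \cite{Mak}. For surfaces of every large genus, Y.~Cai
\cite{Cai} recently obtained the constant $1$.

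In higher dimension the known bounds are much weaker. In the present
normalization, the results of P.~Murillo \cite{Mu}, I.~Kim \cite{Kim}, and
V.~Emery, I.~Kim and P.~Murillo \cite{EKM} give
\[
\kappa\ge\frac{8(n-1)}{n(n+1)},\qquad
\kappa\ge\frac{4}{n+2},\qquad
\kappa\ge\frac{8n+4}{(n+1)(2n+3)}
\]
for real, complex and quaternionic hyperbolic $n$-space, respectively. All
three tend to zero, leaving a gap of order $n$.

We close this gap in the complex case. Let $\HC^n_\C$ be complex hyperbolic
$n$-space with holomorphic sectional curvature $-4$. Its balls have volume
$\frac{\pi^n}{n!}\sinh^{2n}R$, so that $h=2n$.

\begin{thm}\label{main}
For every $n\ge1$ there are closed complex hyperbolic $n$-manifolds $X$ of
arbitrarily large volume with
\[
\sys(X)\ge\frac{n+1}{n(n+2)}\log\vol(X)-c ,
\]
where $c$ depends only on $n$. Hence
\[
2-\frac{2}{n+2}\le\kappa(\HC^n_\C)\le2,
\qquad\text{and}\qquad
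\lim_{n\to\infty}\kappa(\HC^n_\C)=2 .
\]
\end{thm}

This improves the bound of \cite{Kim} by the factor $(n+1)/2$. Already for
$n=2$ it gives $\kappa\ge\frac32$. We know of no published lower bound above
$\frac43$ for any symmetric space.

The examples are arithmetic, and we now recall the lattices involved. Let $K$
be a totally real number field of degree $d$, and $E$ a totally imaginary
quadratic extension of $K$. Let $A$ be a central simple $E$-algebra of degree
$N\ge2$, with an involution $*$ that restricts to the conjugation of $E/K$. Put
\begin{equation}\label{defG}
G=\SU(A,*)=\{x: x^*x=1,\ \Nrd(x)=1\}.
\end{equation}
At each real place of $K$ the algebra $A$ becomes $\mathrm M_N(\C)$, and $*$
becomes the adjoint for a Hermitian form.

\begin{defn}\label{datum}
The pair $(A,*)$ has \emph{type $(p,q)$}, where $1\le p\le q$ and $p+q=N$, if
this form has signature $(p,q)$ at one real place and is definite at all the
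others. The \emph{index} $m$ of $A$ is the degree of the division algebra $D$
with $A\cong\mathrm M_{N/m}(D)$.
\end{defn}

An order $\CQ\subset A$ defines a lattice $\Gamma=G(K)\cap\CQ$ in $\SU(p,q)$,
and an ideal $I\subseteq O_K$ defines its principal congruence subgroup
$\Gamma(I)$; see Section~\ref{sec:est}. Up to conjugacy and commensurability,
every arithmetic lattice in $\SU(1,n)$ arises in this way
\cite[Section~2.3]{PR}. The lattices of the \emph{first type}, treated in
\cite{Kim}, are those with $m=1$. The index turns out to determine the growth
of the systole exactly. We write $\Nm(I)=|O_K/I|$.

\begin{thm}\label{exact}
Let $(A,*)$ have type $(1,n)$ and index $m$. For every ideal $I$ with
$\Nm(I)>2^d$, the quotient $X_I=\Gamma(I)\backslash\HC^n_\C$ is a manifold, and
\[
\sys(X_I)=\frac{\max(m,2)}{n(n+2)}\log\vol(X_I)+O(1),
\]
where the error is bounded independently of $I$.
\end{thm}

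Theorem~\ref{main} is the case $m=n+1$, in which $A$ is a division algebra.

\begin{rem}
The method is that of \cite{KSV}. For a quaternion $x\equiv1\pmod I$ of norm
one, those authors use the relation
\[
2-\Trd(x)=\Nrd(x-1)\in I^2 ,
\]
and the fact that the other Galois conjugates of this number are bounded. The
extensions in \cite{Mu,Kim,EKM} retain a congruence modulo $I^2$. We keep the
right-hand side of the relation instead. In degree $N$ it lies in $I^N$, yet in
real rank one it is no larger than a constant times the top eigenvalue of $x$.
For a division algebra it is also nonzero. This last property is what gives
space-time codes their non-vanishing determinant \cite{SRS,BRV}.
\end{rem}

The lower bound extends to the symmetric space $\HC_{p,q}$ of $\SU(p,q)$, for
which it is always within a factor $2$ of the volume bound.

\begin{thm}\label{higher}
For $1\le p\le q$ and $N=p+q$ we have
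$\kappa(\HC_{p,q})\ge 2qN/(N^2-1)>1$. In particular,
$\kappa(\HC_{p,q})\to2$ as $q/p\to\infty$.
\end{thm}

We give two consequences. A saturated packing of $\HC^n_\C$ by balls of radius
$R$ is only guaranteed the density $\vol B(R)/\vol B(2R)$, which is of order
$e^{-2nR}$. See \cite{BR} for the notion of density in negative curvature. The
exponent can be divided by $n+1$.

\begin{cor}\label{pack}
For every $R\ge1$, the space $\HC^n_\C$ has a periodic packing by balls of
radius $R$ with density at least $c_ne^{-2nR/(n+1)}$, where $c_n>0$.
\end{cor}

The second consequence concerns the \emph{residual girth} of a group
\cite{BM}. This is the least order of a finite quotient into which the word
ball $B_r$ injects. It is at least $|B_r|$, and the free groups of
\cite{Mar,LPS} achieve $O(|B_r|^{3/2})$.

\begin{cor}\label{groups}
For every $\varepsilon>0$ there are a non-elementary torsion-free hyperbolic
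group, a finite generating set, and a constant $C$, such that for every $r$ the
ball $B_r$ injects into a finite quotient of order at most
$C|B_r|^{1+\varepsilon}$. The same holds with an infinite Kazhdan group in
place of the hyperbolic one.
\end{cor}

In complex dimension two, the division algebra construction includes the fake
projective planes \cite{PY}. In the commensurability class of D.~Mumford's
example \cite{Mum}, the additive constant can be removed.

\begin{thm}\label{special}
Let $\Gamma$ be the lattice described in Section~\ref{sec:mumford}. For every
integer $f>1$ prime to $14$, the surface $X_f=\Gamma(f)\backslash\HC^2_\C$
satisfies
\[
\sys(X_f)>\tfrac38\log\chi(X_f),
\]
where $\chi$ is the Euler characteristic.
\end{thm}

We do not determine $\kappa(\HC^n_\C)$ for any fixed $n$. By
Theorem~\ref{exact}, the remaining factor $(n+2)/(n+1)$ cannot be gained along
a principal congruence tower of the above kind. Our results give no improvement
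for real hyperbolic space.

Section~\ref{sec:est} states the norm estimate, and Section~\ref{sec:proof}
proves it. Section~\ref{sec:index} computes the index of the congruence
subgroups. Torsion and translation lengths are treated in
Section~\ref{sec:torsion}. In Section~\ref{sec:short} we construct geodesics
that show the estimate to be sharp. The main theorems are deduced in
Section~\ref{sec:finish}, and Section~\ref{sec:mumford} treats the Mumford
class.

\section{Norm estimate}\label{sec:est}

Fix $(A,*)$ of type $(p,q)$ and index $m$. We extend each real embedding
$\sigma$ of $K$ to an embedding of $E$ in $\C$. The embedding at which the form
is indefinite is written $\sigma=1$, and is used to view $G(K)$ inside
$\SU(p,q)$. The \emph{polynomial} of $x\in A$ means its reduced characteristic
polynomial. It is monic of degree $N$ with coefficients in $E$. The eigenvalues
of $x$ are its complex roots, counted with multiplicity.

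An \emph{order} $\CQ$ is a subring of $A$ that contains $O_E$, is finitely
generated as an $O_E$-module, and spans $A$ over $E$. The polynomial of an
element of $\CQ$ has coefficients in $O_E$. By the Cayley--Hamilton theorem, an
element of $\CQ$ with reduced norm one has its inverse in $\CQ$. Thus
$\Gamma=G(K)\cap\CQ$ is a group.

By the theorem of Borel and Harish-Chandra, $\Gamma$ is a lattice in
$\SU(p,q)$. It is cocompact if $G(K)$ has no nontrivial unipotent element
\cite[Theorems~4.12 and~4.13]{PR}. This holds when $A$ is a division algebra,
since all elements of $A$ are then semisimple.

\begin{defn}
For a nonzero ideal $I\subseteq O_K$, the \emph{principal congruence subgroup}
of level $I$ is the normal subgroup
\[
\Gamma(I)=\Gamma\cap(1+I\CQ).
\]
\end{defn}

Division algebras are available in every type.

\begin{lemma}\label{exist}
For every $(p,q)$ there is a pair $(A,*)$ of type $(p,q)$, with $K=\Q$, in
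which $A$ is a division algebra.
\end{lemma}

\begin{proof}
Take $E=\Q(i)$. By class field theory there is a central division algebra $A$
of degree $N$ over $E$ with invariants $1/N$ and $-1/N$ at the two primes over
$5$, and $0$ elsewhere. Its corestriction to $\Q$ is trivial, so it has an
involution $*$ of the second kind \cite[Theorem~3.1]{KMRT}. On
$A\otimes_\Q\R=\mathrm M_N(\C)$ this involution is the adjoint for a Hermitian
matrix $H$.

For $u=u^*\in A^\times$, the involution $x\mapsto u^{-1}x^*u$ is the adjoint
for $Hu$. The matrices $Hu$ are dense among all Hermitian matrices. So one of
them has signature $(p,q)$.
\end{proof}

For $x\in G(K)$ with eigenvalues $\lambda_1,\dots,\lambda_N$, put
\[
\Lambda(x)=\prod_{j=1}^N\max(1,|\lambda_j|),\qquad
r(x)=\#\{j:\lambda_j\ne1\}.
\]

\begin{thm}\label{norm}
Let $x\ne1$ be a semisimple element of $\Gamma(I)$. Then $r(x)$ is a positive
multiple of $m$, and
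\[
\Lambda(x)\ge\left(\frac{\Nm(I)}{2^d}\right)^{r(x)} .
\]
In particular, if $A$ is a division algebra, then
$\Lambda(x)\ge(2^{-d}\Nm(I))^N$ for every $x\ne1$ in $\Gamma(I)$.
\end{thm}

\section{Proof of norm estimate}\label{sec:proof}

We begin with the divisibility statement, which for quaternions is proved in
\cite[Section~3]{KSV}.

\begin{lemma}\label{divis}
If $y\in I\CQ$ has polynomial $z^N+c_1z^{N-1}+\dots+c_N$, then
$c_j\in I^jO_E$ for every $j$.
\end{lemma}

\begin{proof}
The claim can be checked after localizing at each prime of $O_K$. There $I$ has
a generator $a$, and $y=aw$ with $w$ in the localized order. The polynomial of
$w$ has integral coefficients, and $c_j$ is $a^j$ times the corresponding
coefficient for $w$.
\end{proof}

\begin{lemma}\label{rank}
The rank of any $y\in A$, viewed in $\mathrm M_N(\C)$, is divisible by $m$.
\end{lemma}

\begin{proof}
If the rank is $r$, then the right ideal $yA$ has dimension $rN$ over $E$. It
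is a direct sum of minimal right ideals of $\mathrm M_{N/m}(D)$, each of
dimension $mN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{norm}]
The element $y=x-1$ is semisimple and nonzero, so its rank is $r=r(x)>0$. By
Lemma~\ref{rank}, $m$ divides $r$. The last nonzero coefficient of the
polynomial of $y$ is
\[
c_r=\pm\prod_{\lambda_j\ne1}(\lambda_j-1).
\]
It lies in $I^rO_E$ by Lemma~\ref{divis}. Therefore
\begin{equation}\label{product}
\prod_\sigma|\sigma(c_r)|^2=\mathrm N_{E/\Q}(c_r)\ge\Nm(I)^{2r}.
\end{equation}

For $\sigma\ne1$, the element $x$ lies in a compact unitary group. Its
eigenvalues at $\sigma$ have modulus one, so $|\sigma(c_r)|\le2^r$. For
$\sigma=1$, the inequality $|\lambda-1|\le2\max(1,|\lambda|)$ gives
$|c_r|\le2^r\Lambda(x)$. Substituting in \eqref{product}, we obtain
$2^{dr}\Lambda(x)\ge\Nm(I)^r$.
\end{proof}

\section{The index of congruence subgroups}\label{sec:index}

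For a finite place $v$ of $K$, let $O_v\subset K_v$ be the completed ring of
integers, with maximal ideal $\fp_v$ and uniformizer $\varpi$. Put
$E_v=E\otimes_KK_v$ and $\CQ_v=\CQ\otimes_{O_K}O_v$. For $e\ge0$ let
\[
U_v(e)=G(K_v)\cap(1+\varpi^e\CQ_v),\qquad
U(I)=\prod_vU_v(\ord_vI).
\]
Then $\Gamma(I)=G(K)\cap U(I)$. The group $G$ is simply connected and is
noncompact at $\sigma=1$. So strong approximation \cite[Theorem~7.12]{PR} says
that $G(K)$ is dense in the group $G(\Ad_f)$ of finite adelic points.

Fix a nonempty finite set $S$ of finite places, large enough that the following
holds for $v\notin S$. The place $v$ is odd and unramified in $E$, and $\CQ_v$,
with its involution, is the endomorphism ring of a unimodular Hermitian lattice
of rank $N$ over $O_{E_v}$. We allow $E_v=K_v\times K_v$.

\begin{prop}\label{index}
There are constants $c,C>0$ such that, for all $I$,
\[
c\,\Nm(I)^{N^2-1}\le[\Gamma:\Gamma(I)]\le C\,\Nm(I)^{N^2-1}.
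\]
\end{prop}

\begin{proof}
By strong approximation, the index is the product of the local indices
$[U_v(0):U_v(e)]$ with $e=\ord_vI$. Write $k=\Nm(\fp_v)$.

Let $v\notin S$ and $e\ge1$. Then $U_v(0)$ is the group of integral points of a
smooth group scheme with special fibre $\SL_N$ or $\SU_N$. Hence
\begin{equation}\label{local}
[U_v(0):U_v(e)]=k^{e(N^2-1)}\prod_{j=2}^N\bigl(1-(\pm k)^{-j}\bigr),
\end{equation}
where the sign is $+$ if $v$ splits in $E$ and $-$ otherwise. The product of
the correction factors over any set of places is bounded above and below,
because $\sum_v\Nm(\fp_v)^{-2}$ converges.

Let $v\in S$, and let $\fg$ be the Lie algebra of $G$. For large $e$ the
exponential map identifies $\varpi^e(\fg(K_v)\cap\CQ_v)$ with $U_v(e)$,
compatibly with Haar measures. So the local index is within a constant factor
of $k^{e(N^2-1)}$.
\end{proof}

\section{Torsion elements and translation lengths}\label{sec:torsion}

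The eigenvalues of an element of $\SU(p,q)$ are permuted by
$\lambda\mapsto1/\bar\lambda$. At most $p$ of them lie outside the unit circle.
Write their moduli as $e^{t_1},\dots,e^{t_p}$, padding with $t_i=0$. We
normalize the metric on $\HC_{p,q}$ so that a semisimple element $x$ has
translation length
\begin{equation}\label{length}
\ell(x)=\Bigl(\sum_{i=1}^pt_i^2\Bigr)^{1/2}\ge\frac{\log\Lambda(x)}{\sqrt p}.
\end{equation}
For $p=1$ this is the metric of $\HC^n_\C$, and $\ell(x)=\log\Lambda(x)$. A
closed geodesic in a quotient manifold corresponds to a semisimple element of
positive translation length, and conversely.

\begin{cor}\label{lower}
Suppose that $\Nm(I)>2^d$. Then $\Gamma(I)$ is torsion free, and the manifold
$X_I=\Gamma(I)\backslash\HC_{p,q}$ satisfies
\begin{align}
\sys(X_I)&\ge\frac{\max(m,2)}{\sqrt p}\,\log\frac{\Nm(I)}{2^d},\label{syslow}\\
\log\vol(X_I)&=(N^2-1)\log\Nm(I)+O(1).\label{vol}
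\end{align}
\end{cor}

\begin{proof}
Let $x\ne1$ be a semisimple element of $\Gamma(I)$. Theorem~\ref{norm} gives
$\Lambda(x)>1$. So $x$ has infinite order, and at least two of its eigenvalues
lie off the unit circle. Thus $r(x)\ge\max(m,2)$, and \eqref{syslow} follows
from Theorem~\ref{norm} and \eqref{length}.

Elements of finite order are semisimple, so $\Gamma(I)$ is torsion free. Being
discrete, it acts freely. Finally, \eqref{vol} follows from
Proposition~\ref{index}.
\end{proof}

\section{Short geodesics}\label{sec:short}

In this section $(A,*)$ has type $(1,N-1)$. We show that the exponent in
Theorem~\ref{norm} cannot be increased.

\begin{prop}\label{short}
There is a constant $C$ such that every $\Gamma(I)$ contains a semisimple
element $x$ with $1<\Lambda(x)\le C\,\Nm(I)^N$.
\end{prop}

We will first choose the polynomial of $x$, then realize it at each place, and
finally pass from the adeles to $K$.

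Polynomials of elements of $G$ have the form $\sum_ja_jz^{N-j}$ with
\[
a_0=1,\qquad a_{N-j}=(-1)^N\bar a_j .
\]
Such polynomials form an affine space $\CP$ over $K$. Those with coefficients
in $O_E$ form a coset
\[
\CP(O_K)=P_0+V,\qquad P_0=(z-1)^N,
\]
of an $O_K$-lattice $V$ of rank $N-1$. The roots of a member of $\CP(\R)$ are
permuted by $\lambda\mapsto1/\bar\lambda$.

\begin{lemma}\label{good}
Let $v\notin S$ and $e\ge0$. If $P\in\CP(O_v)$ and
$P\equiv P_0\pmod{\varpi^{Ne}}$, then $P$ is the polynomial of an element of
$U_v(e)$.
\end{lemma}

\begin{proof}
The algebra $E_v[z]/(P)$ has an involution $*$ that conjugates $E_v$ and sends
$z$ to $z^{-1}$. The element $y=(z-1)/\varpi^e$ is a root of
$\varpi^{-Ne}P(1+\varpi^ey)$, which is monic and integral by hypothesis. So
$B=O_{E_v}[y]$ is free of rank $N$ over $O_{E_v}$. It contains $z$. It contains
$z^{-1}$ as well, since $P(0)=\pm1$. It is stable under $*$, since
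$y^*=-yz^{-1}$.

As $B$ is monogenic, $\Hom(B,O_{E_v})$ is a free $B$-module of rank one. Let
$B_0$ be the fixed ring of $*$. Since $v$ is unramified,
$B=B_0\otimes_{O_v}O_{E_v}$. Hence $\Hom(B_0,O_v)$ is an invertible module over
the semilocal ring $B_0$, and so it has a generator $\varphi$.

Extend $\varphi$ linearly to $B$. Then $(b,b')\mapsto\varphi(b^*b')$ is a
unimodular Hermitian form on $B$. Multiplication by $z$ preserves this form,
has polynomial $P$ and determinant one, and is congruent to the identity modulo
$\varpi^e$. All unimodular Hermitian lattices of rank $N$ over $O_{E_v}$ are
isometric, so we obtain an element of $U_v(e)$.
\end{proof}

\begin{lemma}\label{bad}
For each $v\in S$ there is an integer $e_v$, and for each $e\ge e_v$ there is a
polynomial $P_{v,e}\in\CP(O_v)$, with the following property. Suppose that
$P\in\CP(O_v)$ and $P\equiv P_{v,e}\pmod{\varpi^{Ne+e_v}}$. Then $P$ is the
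polynomial of an element of $G(K_v)$ whose centralizer is an anisotropic torus.
Moreover, every conjugacy class of $G(K_v)$ with polynomial $P$ meets $U_v(e)$.
\end{lemma}

\begin{proof}
Over $K_v$ the group $G$ has an anisotropic maximal torus $T$
\cite[Theorem~6.21]{PR}. Choose a regular element $Y$ of its Lie algebra. Then
$Y^*=-Y$, the polynomial $F$ of $Y$ is separable, and $B=E_v[Y]$ is a
$*$-stable \'etale algebra of degree $N$ over $E_v$.

The elements of $\fg(K_v)$ with polynomial $F$ fall into finitely many
$G(K_v)$-classes, parametrized by the kernel of
$H^1(K_v,T)\to H^1(K_v,G)$. Choose representatives $Y=Y_1,\dots,Y_s$. After
rescaling $Y$, we may assume that they all lie in $\CQ_v$.

Let $P_{v,e}$ be the polynomial of $\exp(\varpi^eY)$. For $P$ as in the
statement, put
\[
F_P(z)=\varpi^{-Ne}P(1+\varpi^ez).
\]
By taking $e_v$ large we make $F_P$ as close to $F$ as we please, uniformly in
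$e$ and $P$. Since $F'(Y)$ is invertible in $B$, Hensel's lemma gives a unique
root $y\in B$ of $F_P$ near $Y$. It generates $B$, so its polynomial is $F_P$.
Hence $x=1+\varpi^ey$ has polynomial $P$, and in particular reduced norm one.

By the symmetry of $P$, the element $(x^*)^{-1}$ is also a root of $P$. Now
\[
\varpi^{-e}\bigl((x^*)^{-1}-1\bigr)=-y^*(x^*)^{-1}
\]
is a root of $F_P$ near $-Y^*=Y$, so it equals $y$. Therefore $x^*x=1$. Thus
$x$ is a regular element of $T(K_v)$.

The classes with polynomial $P$ are parametrized by the same kernel as before.
They are represented by the images of $x$ under the isomorphisms
$B\to E_v[Y_i]$ that send $Y$ to $Y_i$. These images are $1+\varpi^ey_i$ with
$y_i$ near $Y_i$. As $\CQ_v$ is open, they lie in $U_v(e)$ once $e_v$ is large
enough.
\end{proof}

\begin{lemma}\label{arch}
There is a constant $C$ such that, for every nonzero ideal $J\subseteq O_K$,
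every coset of $JV$ in $\CP(O_K)$ contains a polynomial $P$ with the following
properties.
\begin{enumerate}
\item For $\sigma\ne1$, the roots of $\sigma(P)$ are distinct and have modulus
one.
\item For $\sigma=1$, there are $N-2$ distinct roots of modulus one, and two
further roots $\lambda$, $1/\bar\lambda$ with $1<|\lambda|\le C\,\Nm(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V_\sigma$ be the real vector space obtained from $V$ through $\sigma$. If
a simple root lies on the unit circle, it stays there under small perturbations
that preserve the symmetry $\lambda\mapsto1/\bar\lambda$. Hence, for
$\sigma\ne1$, there is a ball $\Omega_\sigma\subset V_\sigma$ such that (1)
holds on $P_0+\Omega_\sigma$.

For $\sigma=1$, choose a polynomial $R$ of degree $N-2$ with distinct roots on
the unit circle, scaled so that $zR\in V_1$. As a binary form of degree $N$,
the polynomial $zR$ has these $N-2$ roots together with simple roots at $0$ and
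$\infty$. Let $\Omega_1$ be a small ball about $zR$, and let $t$ be large. For
$P\in P_0+t\Omega_1$, the polynomial $P/t$ is close to $zR$. So $P$ has $N-2$
distinct roots on the circle, and a pair $\lambda$, $1/\bar\lambda$ off it.
Since $P$ is monic with coefficients $O(t)$, we have $|\lambda|=O(t)$.

Fix a small $\eta>0$. By Minkowski's theorem there is a nonzero $a\in J$ with
$|\sigma(a)|\le\eta$ for $\sigma\ne1$, and $|a|\le C_\eta\Nm(J)$. The lattice
$aV\subseteq JV$ has a fundamental domain whose projection to $V_\sigma$ has
diameter $O(|\sigma(a)|)$. Take $\eta$ small enough, and then let $t$ be a
large constant multiple of $\Nm(J)$. Every coset of $aV$ then meets
$t\Omega_1\times\prod_{\sigma\ne1}\Omega_\sigma$.
\end{proof}

The passage to $K$ rests on R.~Kottwitz's local-global principle for conjugacy
classes, which we state for our group. Let $P\in\CP(K)$ be separable. The
quasi-split inner form of $G$ has a rational point with polynomial $P$
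\cite[Theorem~4.1]{Ko1}. Let $T$ be its centralizer, and $L$ the cocharacter
lattice of $T$. Subscripts below denote coinvariants.

\begin{thm}[{Kottwitz \cite[Section~6, Theorem~6.6]{Ko2}}]\label{kott}
To each $x\in G(\Ad)$ whose components all have polynomial $P$, there is
attached an element $\obs(x)$ of the torsion subgroup of
$L_{\Gal(\bar K/K)}$. It vanishes if and only if $x$ is $G(\Ad)$-conjugate to
an element of $G(K)$.

For a finite place $v$, the classes of $G(K_v)$ with polynomial $P$ form a
torsor under $H^1(K_v,T)$, which is the torsion subgroup of
$L_{\Gal(\bar K_v/K_v)}$. Translating the class of $x_v$ by an element of this
group changes $\obs(x)$ by the natural image of that element.
\end{thm}

The torsor statement uses $H^1(K_v,G)=1$; see \cite[Theorem~6.4]{PR}.

\begin{proof}[Proof of Proposition~\ref{short}]
Multiplying $I$ by a fixed ideal only shrinks $\Gamma(I)$ and changes $C$. So
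we may assume that $\ord_vI\ge e_v$ for all $v\in S$. Put
$J=I^N\prod_{v\in S}\fp_v^{e_v}$.

By the Chinese remainder theorem, there is a coset of $JV$ in $\CP(O_K)$ whose
members satisfy the congruences of Lemmas~\ref{good} and~\ref{bad} at every
finite place, with $e=\ord_vI$. Choose $P$ in this coset by Lemma~\ref{arch}.
It is separable.

At $\sigma\ne1$, it is the polynomial of a diagonal element of $\SU(N)$. At
$\sigma=1$, it is the polynomial of an element of $\SU(1,N-1)$: let $\lambda$
and $1/\bar\lambda$ act on the two isotropic lines of a hyperbolic plane, and
let the other roots act diagonally on its orthogonal complement. Together with
Lemmas~\ref{good} and~\ref{bad}, this gives $x\in G(\Ad)$ with polynomial $P$
at every place, and with finite part $x_f\in U(I)$.

Choose $v\in S$. The torus $T$ is anisotropic over $K_v$, so
$L_{\Gal(\bar K_v/K_v)}$ is finite. This group maps onto $L_{\Gal(\bar K/K)}$.
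By Theorem~\ref{kott} we can therefore make $\obs(x)$ vanish by changing the
class of $x_v$. By Lemma~\ref{bad} we can do so while keeping $x_f$ in $U(I)$.

Thus there are $\gamma\in G(K)$ with polynomial $P$, and $g\in G(\Ad_f)$, such
that $g\gamma g^{-1}\in U(I)$. By strong approximation, $g=u\delta$ with
$u\in U(I)$ and $\delta\in G(K)$. Then $\delta\gamma\delta^{-1}$ lies in
$\Gamma(I)$, is semisimple, and has
\[
1<\Lambda(\delta\gamma\delta^{-1})=|\lambda|\le C\,\Nm(J)=O(\Nm(I)^N).\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a division algebra of type $(1,n)$ over $K=\Q$, by Lemma~\ref{exist}. Here
$m=N=n+1$ and $N^2-1=n(n+2)$. For $f\ge3$, Corollary~\ref{lower} shows that the
quotient $X_f$ by $\Gamma(f)$ is a closed manifold with
\[
\sys(X_f)\ge(n+1)\log(f/2),\qquad
\log\vol(X_f)=n(n+2)\log f+O(1).
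\]
This proves the first claim. Multiplying the constant by $h=2n$ gives the lower
bound for $\kappa$, and the upper bound is \eqref{moore}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Put $m'=\max(m,2)$. By Corollary~\ref{lower}, it remains to show that
\begin{equation}\label{sysup}
\sys(X_I)\le m'\log\Nm(I)+O(1).
\end{equation}

Write $A=\End_D(W)$. At $\sigma=1$, a $D$-subspace of $W$ of dimension $m'/m$
determines a subspace of $\C^N$ of dimension $m'$. Such subspaces are dense in
the Grassmannian, because $W$ is dense in $W\otimes_K\R$. So one of them is
nondegenerate and indefinite. The orthogonal projection onto it is an
idempotent $e=e^*\in A$. The algebra $A'=eAe$ has degree $m'$, and $(A',*)$ has
type $(1,m'-1)$.

Choose an order $\CQ'\subset A'$, and an integer $b\geq1$ with
$b\CQ'\subseteq\CQ$. The map $x\mapsto x+(1-e)$ sends the principal congruence
subgroup of level $bI$ for $\CQ'$ into $\Gamma(I)$. It preserves $\Lambda$ and
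semisimplicity. Proposition~\ref{short}, applied to $A'$, now gives
\eqref{sysup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
In the coordinates of \eqref{length}, the positive restricted roots of
$\SU(p,q)$ are $t_i\pm t_j$ for $i<j$, $t_i$, and $2t_i$. Their multiplicities
are $2$, $2(q-p)$ and $1$. Their sum is $2\sum_i(N+1-2i)t_i$, and $h$ is the
norm of this linear form. By the Cauchy--Schwarz inequality,
\[
h=2\Bigl(\sum_{i=1}^p(N+1-2i)^2\Bigr)^{1/2}\ge2q\sqrt p .
\]
Apply Corollary~\ref{lower} to a division algebra of type $(p,q)$. We obtain
\begin{equation}\label{kappa0}
\kappa(\HC_{p,q})\ge\kappa_0:=\frac{hN}{\sqrt p\,(N^2-1)}\ge\frac{2qN}{N^2-1}.
\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pack}]
Use the manifolds in the proof of Theorem~\ref{main}. Let $f\ge3$ be the least
integer with $(n+1)\log(f/2)\ge2R$. Then $f=O(e^{2R/(n+1)})$, and an open ball
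of radius $R$ embeds in $X_f$. Its lifts form a periodic packing of density
\[
\frac{\vol B(R)}{\vol(X_f)}
\ge c_n\exp\Bigl(2nR-\frac{2n(n+2)}{n+1}R\Bigr)=c_ne^{-2nR/(n+1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Let $p$ be $1$ or $2$. Choose $q$ so large that the number $\kappa_0$ in
\eqref{kappa0} exceeds $2/(1+\varepsilon)$. Take a division algebra of type
$(p,q)$ with $K=\Q$, and put $\Delta=\Gamma(3)$. This is a torsion-free
cocompact lattice. It is hyperbolic if $p=1$, and it has Kazhdan's property (T)
if $p=2$.

Fix a point $o\in\HC_{p,q}$, and a number $\delta$ such that every point is
within $\delta$ of the orbit $\Delta o$. For $L>2\delta$, take as generators
the elements that move $o$ by at most $L$. Subdividing geodesics shows that
$B_r$ contains every element that moves $o$ by at most $r(L-2\delta)$. Hence,
for any fixed $h'<h$, there is $c>0$ with
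\[
|B_r|\ge c\,e^{h'r(L-2\delta)}\qquad\text{for all }r.
\]

Let $f$ be the least multiple of $3$ with $(N/\sqrt p)\log(f/2)>2rL$. By
\eqref{syslow}, the group $\Gamma(f)$ meets $B_{2r}$ trivially. So $B_r$
injects into $\Delta/\Gamma(f)$. By Proposition~\ref{index}, this quotient has
order $O(f^{N^2-1})=O(e^{2hrL/\kappa_0})$. It remains to choose $h'$ close to
$h$, and $L$ large, so that
$2hL/\kappa_0\le(1+\varepsilon)h'(L-2\delta)$.
\end{proof}

\section{The systole in the Mumford class}\label{sec:mumford}

Let $K=\Q$ and $E=\Q(\sqrt{-7})$. The prime $2$ splits in $E$. Let $A$ be the
division algebra of degree $3$ with invariants $\pm\frac13$ at the two primes
over $2$, and $0$ elsewhere. As in Lemma~\ref{exist}, give it an involution of
type $(1,2)$.

At each odd prime, $A$ is the endomorphism algebra of a Hermitian space of
dimension three. Since the dimension is odd, this space contains a unimodular
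lattice after the form is rescaled. Choose an order $\CQ$ that is maximal at
$2$, and is the endomorphism ring of such a lattice at every odd prime. Let
$\Gamma=G(\Q)\cap\CQ$.

The groups $U_v(0)$ are hyperspecial away from $2$ and $7$, and are maximal
parahoric at $2$ and $7$. So $\Gamma$ is a principal arithmetic subgroup for
the pair $(7,2)$ in the classification of G.~Prasad and S.-K.~Yeung \cite{PY}.
This is the commensurability class of Mumford's surface. Their volume formula
gives the Euler--Poincar\'e characteristic
\begin{equation}\label{euler}
\chi(\Gamma)=3\cdot\tfrac14\,\zeta(-1)L_{E/\Q}(-2)\cdot(2-1)^2(2+1)=\tfrac37,
\end{equation}
since $\zeta(-1)=-\frac1{12}$ and $L_{E/\Q}(-2)=-\frac{16}7$.

In this case Theorem~\ref{norm} can be sharpened.

\begin{lemma}\label{cubic}
For $f\ge3$, every $x\ne1$ in $\Gamma(f)$ satisfies
\[
\Lambda(x)\ge\tfrac{\sqrt7}{2}f^3-2>f^3 .
\]
\end{lemma}

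\begin{proof}
The polynomial of $x$ is $z^3-\tau z^2+\bar\tau z-1$, where $\tau=\Trd(x)$.
Hence $\Nrd(x-1)=\tau-\bar\tau$. This number is nonzero, since $A$ is a
division algebra. It is purely imaginary, and it lies in $f^3O_E$ by
Lemma~\ref{divis}. The purely imaginary elements of $O_E$ are the integer
multiples of $\sqrt{-7}$. Therefore
\[
\sqrt7f^3\le2|\tau|\le2(\Lambda(x)+2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{special}]
Since $f$ is prime to $14$, formula \eqref{local} applies at every prime
dividing $f$. For $N=3$ its correction factors are less than one. By
\eqref{euler},
\[
\chi(X_f)=\tfrac37[\Gamma:\Gamma(f)]<f^8 .
\]
Lemma~\ref{cubic} now gives $\sys(X_f)>3\log f>\frac38\log\chi(X_f)$.
\end{proof}

Table~\ref{tab} lists the first prime levels. The lower bound for the systole
comes from Lemma~\ref{cubic}. The upper bound is the volume bound. By
Hirzebruch proportionality $\vol(X)=\frac{\pi^2}{6}\chi(X)$, so it reads
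$\sinh^4(\sys(X)/2)\le\chi(X)/3$.

\begin{table}[ht]
\begin{tabular}{|r||l|r|c|c|c|}
\hline
$f$ & $\Gamma/\Gamma(f)$ & $\chi(X_f)$ & $\frac38\log\chi$ & $\sys\ge$ &
$\sys\le$\\
\hline\hline
3 & $\SU_3(\mathbb F_3)$ & 2592 & 2.95 & 3.51 & 4.79\\
5 & $\SU_3(\mathbb F_5)$ & 162000 & 4.50 & 5.09 & 6.84\\
11 & $\SL_3(\mathbb F_{11})$ & 91040400 & 6.87 & 7.47 & 10.01\\
13 & $\SU_3(\mathbb F_{13})$ & 347688432 & 7.38 & 7.97 & 10.68\\
\hline
\end{tabular}
\vskip0.4cm
\caption{Surfaces of small prime level in the Mumford class}\label{tab}
\end{table}

\end{document}
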